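\documentclass[a4paper,leqno]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage[a4paper,total={5.5in,8.5in}]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{ThmA}{Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\setlist[enumerate]{label=(\arabic*),leftmargin=*}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bO}{\mathbb O}
\newcommand{\bF}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\hM}{\hat M}
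\newcommand{\hG}{\hat\Gamma}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}

\title{Counterexamples to Langlands duality and to the\\
skein--Donaldson--Thomas comparison for $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The AKSZ field theory with target $BG$ assigns a $(-1)$-shifted symplectic character stack to a closed oriented $3$-manifold. The Donaldson--Thomas cohomology of this stack was conjectured to be invariant under Langlands duality, and to compute the skein module at generic parameter. We disprove both conjectures, on infinitely many hyperbolic manifolds. Duality fails for $(\Sp_{2r},\SO_{2r+1})$ for every $r\geq1$. We also show that the Kauffman bracket skein module can exceed its predicted dimension by an arbitrarily large amount. Both discrepancies come from ideal points of character curves.
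\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\subsection*{Motivation}

\paragraph{The AKSZ theory of local systems.}
For a complex reductive group $G$, the stack $BG$ is $2$-shifted symplectic \cite{PTVV}. The character stacks $\Loc_G(Y)=\mathrm{Map}(Y_B,BG)$ form a fully extended topological field theory with values in lagrangian correspondences \cite{CHS}. Bozec, Calaque and Scherotzke \cite{BCS} factor the analogous theory with target $\mathbf{Perf}$, which contains every $B\GL_n$, through Calabi--Yau cospans.

These are classical field theories, and a main reason for building them is to quantize them. The first thing one asks of a quantization is the space of states of a closed oriented $3$-manifold $Y$. There are two candidates.

\paragraph{Donaldson--Thomas cohomology.}
The stack $\Loc_G(Y)$ is $(-1)$-shifted symplectic, and Reidemeister torsion orients it \cite{NS,KPS}. It therefore carries a perverse sheaf of vanishing cycles $\varphi$ \cite{BBDJS,BBBBJ}. We write
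\[
\cH^\bullet_G(Y):=\mathrm H^\bullet\big(\Loc_G(Y),\varphi\big)\,.
\]
For the groups $\GL_n$ these spaces form the cohomological Hall algebra of $Y$ \cite{KPS}. For $\SL_2$, the corresponding perverse sheaf on the representation scheme has as its cohomology the framed Floer homology $HP^\bullet_\#(Y)$ of Abouzaid--Manolescu \cite{AM}.

\paragraph{Skein modules.}
Deformation quantization leads instead to skein modules. For $\SL_2$ one gets the Kauffman bracket skein module $\Sk(Y)$ over $\C(t)$, which is finite dimensional by \cite{GJS}.

\subsection*{Results}

\paragraph{Expectations.}
Two conjectures have guided the study of these spaces.
\begin{itemize}
\item[(L)] For $G$ semisimple with Langlands dual $G^\vee$, the graded vector spaces $\cH^\bullet_G(Y)$ and $\cH^\bullet_{G^\vee}(Y)$ are isomorphic. This form of $S$-duality goes back to Ben-Zvi, Gunningham, Jordan and Safronov; see \cite{Jor} for skein modules and \cite{BDIKP} for Donaldson--Thomas cohomology.
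\item[(S)] One has $\dim_{\C(t)}\Sk(Y)=\dim HP^0_\#(Y)$. This comparison was proposed by Gunningham and Safronov \cite[Conjecture D]{GS}, following \cite{GJS}, and is tested in this numerical form in \cite{DKS}.
\end{itemize}
We show that both are false.

\paragraph{Intersections at infinity.}
Let $K$ be a two-bridge knot with exterior $E$, meridian $\mu$ and longitude $\lambda$. Let $Y$ be the Dehn filling of $E$ along $\gamma=\lambda\mu^{-p}$. In the classical theory, $\Loc_G(Y)$ is the intersection of two lagrangians over $\Loc_G(\partial E)$. They are not compact, and we measure how much they meet at infinity.

Let $\Delta$ be the Alexander polynomial of $K$, and let $A(M,L)$ be its nonabelian $A$-polynomial, taken with multiplicities (see \S\ref{ssec-recollection}). We call $(K,p)$ \emph{admissible} if
\begin{itemize}
\item[--] $p$ is even and nonzero,
\item[--] $\Delta$ does not vanish at any $p$-th root of unity,
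\item[--] neither $A(M,M^p)$ nor $A(M,-M^p)$ is identically zero.
\end{itemize}
With $c$ an indeterminate, we set
\[
k_\pm:=\mathrm{ord}_{M=0}\,A(M,\pm M^p)-\mathrm{ord}_{M=0}\,A(M,cM^p)\;\geq\;0\,.
\]
These numbers count, with multiplicities, the ideal points over $M=0$ at which the eigenvalue of $\gamma$ is $\pm1$. They vanish unless $\gamma$ is a boundary slope \cite{CCGLS}.

\paragraph{The defect of Langlands duality.}

\begin{ThmA}\label{thmA}
Let $(K,p)$ be admissible.
\begin{enumerate}
\item The spaces $\cH^i_{\SL_2}(Y)$ and $\cH^i_{\PGL_2}(Y)$ have the same dimension for $i\neq0$, and
\[
\dim\cH^0_{\SL_2}(Y)-\dim\cH^0_{\PGL_2}(Y)=\tfrac12(k_--k_+)\,.
\]
\item If $k_+\neq k_-$, then $\cH^\bullet_{\Sp_{2r}}(Y)\not\simeq\cH^\bullet_{\SO_{2r+1}}(Y)$ for every $r\geq1$.
\end{enumerate}
\end{ThmA}

In particular (L) does hold for $\SL_2$ when $\gamma$ is not a boundary slope. When $k_->k_+$, its failure cannot be repaired by another choice of orientation on which the center acts trivially (Remark~\ref{rem-orientations}).

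\paragraph{Skein modules see ideal points.}
Let $\ell(Y)$ be the length of the $\SL_2$-character scheme of $Y$, which is finite in the admissible case.

\begin{ThmA}\label{thmB}
Let $(K,p)$ be admissible. Then
\[
\dim HP^0_\#(Y)\leq\ell(Y)\qquad\text{and}\qquad\dim_{\C(t)}\Sk(Y)\geq\ell(Y)+k_+\,.
\]
\end{ThmA}

\paragraph{The counterexamples.}
Let $K_n=J(2,2n)$ be the twist knots, so that $K_{-1}=4_1$, $K_2=5_2$ and $K_{-2}=6_1$. We orient their longitudes as in \S\ref{ssec-twist}.

\begin{ThmA}\label{thmC}
The following pairs are admissible and have the indicated invariants.
\[
\begin{array}{l|c|c|c}
\quad K & p & k_+ & k_-\\ \hline
K_n\,,\ \ n\geq2 & 4n+2 & 0 & 2\\
K_{-m}\,,\ m\geq2 & -4m & 2 & 0\\
K_{-m}\,,\ m\geq1 & 4 & 2m & 0
\end{array}
\]
The manifolds in the first two rows are hyperbolic. Hence \textup{(L)} and \textup{(S)} fail for infinitely many closed hyperbolic $3$-manifolds, and both discrepancies are unbounded along the third row.
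\end{ThmA}

For instance, for $(5_2,10)$ the spaces $\cH^0_{\SL_2}$ and $\cH^0_{\PGL_2}$ have dimensions $8$ and $7$. For $(4_1,4)$ the character scheme consists of five reduced points, while the skein module has dimension at least seven.

Theorem~\ref{thmB} gives only a lower bound for the skein module. Our results do not refute Langlands duality for skein modules. Nor do they refute the variant of (S) in which the skein module is first completed at $t=-1$, since the excess that we find disappears in that completion.

\medskip

Throughout, stacks are defined over $\C$ and cohomology has complex coefficients.

\subsection*{Outline of the paper}

The first section counts the representations of $\pi_1(Y)$ and proves Theorem~\ref{thmC}. The second proves Theorem~\ref{thmA}, by a direct computation in rank one followed by equivariant localization. The third presents $\Sk(Y)$ as half of the cokernel of a $q$-difference operator, and proves Theorem~\ref{thmB} by comparing all solutions of the transposed equation with the bounded ones. Appendix~\ref{appendix} proves the gluing formula used there.

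\subsection*{Related works}

\paragraph{Langlands duality.}
Evidence for duality comes mostly from Seifert manifolds and torus bundles; see \cite{Jor}, and \cite{Kau} for (L) on the $3$-torus in the case of $\SL_n$ with $n$ prime. Pei \cite{Pei} argues on physical grounds that the dimensions of skein modules of certain manifolds with reduced holonomy differ for dual groups. That statement concerns skein modules rather than $\cH^\bullet_G$.

\paragraph{Skein modules of Dehn fillings.}
Detcherry, Kalfagianni and Sikora \cite{DKS} prove that $\dim\Sk(Y)\leq\ell(Y)$ under a tameness assumption on the skein module over Laurent polynomials. They apply this to fillings of the figure-eight knot, leaving out the slopes $0$ and $\pm4$. Theorem~\ref{thmB} shows that their inequality fails at $\pm4$. That characters escape to infinity at boundary slopes is classical in Culler--Shalen theory, and enters the surgery formulas for the $\SL_2(\C)$ Casson invariant \cite{BC}.

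\paragraph{Modules over the quantum torus.}
Berest and Samuelson \cite{BS} studied knot skein modules as equivariant modules over the quantum torus. Lemma~\ref{lem-index} is a standard index argument for $q$-difference equations (cf.~\cite{Sab}). Proposition~\ref{prop-gluing} is in the spirit of the results of Gunningham, Jordan and Vazirani \cite{GJV}, and we include a direct proof.


\section{Character schemes of Dehn fillings}

\subsection{Recollection on two-bridge knots}\label{ssec-recollection}

The group $\pi=\pi_1(E)$ is generated by two conjugate meridians $a=\mu$ and $b$. Put $x=\tr a$, $y=\tr ab^{-1}$ and $d=(|\Delta(-1)|-1)/2$. We use the following facts, for which we refer to \cite{Ril72,Ril84,Le}.
\begin{enumerate}[label=(R\arabic*)]
\item The $\SL_2$-character scheme of $\pi$ has coordinate ring $\C[x,y]/\big((y-2)\Phi(x,y)\big)$, where $\Phi$ is even in $x$ and monic of degree $d$ in $y$. The reducible characters are those with $y=2$.
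\item Let $X=\{\Phi=0\}$, and let $\tilde X\to X$ be the double cover obtained by setting $x=M+M^{-1}$. There is a representation of $\pi$ over $\C[\tilde X]$ with
\[
\rho(a)=\begin{pmatrix}M&1\\0&M^{-1}\end{pmatrix},\qquad
\rho(b)=\begin{pmatrix}M&0\\2-y&M^{-1}\end{pmatrix}.
\]
\item Up to a unit, $\Phi(M+M^{-1},2)=\Delta(M^2)$.
\item The polynomial $\Phi(0,y)$ has $d$ simple roots. They are the binary dihedral characters.
\item At every point of $\tilde X$ with $M=\pm1$, the matrix $\rho(\lambda)$ has trace $-2$.
\end{enumerate}

The matrix $\rho(\lambda)$ commutes with $\rho(a)$, so it is upper triangular. We define $A(M,L)$ as the characteristic polynomial, in the variable $L$, of its upper left entry acting on the free $\C[M^{\pm1}]$-module $\C[\tilde X]$. Since $\lambda$ lies in the second commutator subgroup of $\pi$, this entry equals $1$ at reducible and at binary dihedral characters.

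From now on $(K,p)$ is admissible. Commutation with $\rho(a)$ gives
\begin{equation}\label{eq-gamma}
\rho(\gamma)=\begin{pmatrix}\Gamma&h\\0&\Gamma^{-1}\end{pmatrix},\qquad\Gamma-\Gamma^{-1}=(M-M^{-1})\,h\,,
\end{equation}
and $\det(c-\Gamma)=M^{-pd}A(M,cM^p)$.

The \emph{span} of a nonzero Laurent polynomial in $M$ is the difference between its highest and lowest exponents. If an endomorphism of a free $\C[M^{\pm1}]$-module has nonzero determinant, the dimension of its cokernel is the span of that determinant. Put $D=\spn A(M,cM^p)$. The involution $M\mapsto M^{-1}$ of $\tilde X$ inverts $\Gamma$, so the drop in degree at $M=\infty$ equals the jump in order at $M=0$. Hence
\begin{equation}\label{eq-span}
\spn A(M,\pm M^p)=D-2k_\pm\,.
\end{equation}

\subsection{Counting representations}

\begin{lemma}\label{lem-reducible}
Let $G$ be reductive of semisimple rank at most one. A representation $\rho$ of $\pi_1(Y)$ in a Borel subgroup of $G$ is conjugate into a maximal torus, and $\mathrm H^1(Y,\mathrm{Ad}\,\rho)=0$.
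\end{lemma}

\begin{proof}
It suffices to show that $\mathrm H^1(Y,\chi)=0$ for every character $\chi$ of $\mathrm H_1(Y)=\Z/p$. This is clear if $\chi$ is trivial. Otherwise $\mathrm H^1(Y,\chi)\subset\mathrm H^1(E,\chi)$, and the latter vanishes because $\Delta(\chi(\mu))\neq0$.
\end{proof}

Inside the scheme of irreducible characters of $\pi$, let $Z_\pm$ be the closed subscheme defined by $\rho(\gamma)=\pm1$. Let $z_\pm$ be its length.

\begin{proposition}\label{prop-count}
We have
\[
z_+=\tfrac12D-k_+\,,\qquad z_-=\tfrac12D-k_--d\,,\qquad\ell(Y)=z_++\tfrac12|p|+1\,.
\]
The $d$ binary dihedral characters all lie in $Z_+\sqcup Z_-$.
\end{proposition}

\begin{proof}
At a reducible point of $\tilde X$ we have $\Gamma=M^{-p}$ and $\Delta(M^2)=0$, so $\Gamma\neq\pm1$ there by admissibility. Thus the preimage of $Z_\pm$ in $\tilde X$ is the scheme $\{\Gamma=\pm1,\,h=0\}$, and it has length $2z_\pm$. Away from $M=\pm1$, the equation $h=0$ is redundant by \eqref{eq-gamma}.

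At $M=\pm1$ we have $\Gamma=-1$, by (R5) and since $p$ is even. So $2z_+$ is the length of $\{\Gamma=1\}$, which is $D-2k_+$ by \eqref{eq-span}. Near $M=\pm1$ the function $\Gamma-1$ is invertible, so $\Gamma+1$ and $(M-M^{-1})h$ generate the same ideal. The function $M-M^{-1}$ is a nonzerodivisor whose zero scheme has length $2d$. Hence $D-2k_-=2z_-+2d$.

By Lemma~\ref{lem-reducible}, the reducible characters of $\pi_1(Y)$ are isolated reduced points, and there are $\frac12|p|+1$ of them. Finally, at a binary dihedral character $M=\pm i$ and $\Gamma=M^{-p}=\pm1$.
\end{proof}

\subsection{Twist knots}\label{ssec-twist}

Hoste and Shanahan \cite{HS} prove that, for a suitable orientation of $\lambda$, the nonabelian $A$-polynomial $A_n$ of $K_n$ is irreducible and is given by the recursion
\[
A_n=B\,A_{n-1}-C\,A_{n-2}\quad(n\geq3)\,,\qquad A_n=B\,A_{n+1}-C\,A_{n+2}\quad(n\leq-2)\,.
\]
Here $A_0=1$, $A_1=L+M^6$, and
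\begin{align*}
B&=M^4+M^8+L(-1+2M^2+2M^4+2M^6-M^8)+L^2(1+M^4)\,,\\
C&=M^4(L+M^2)^4\,,\\
A_{-1}&=M^4+L(-1+M^2+2M^4+M^6-M^8)+L^2M^4\,,\\
A_2&=M^{14}+L(M^4-M^6+2M^{10}+2M^{12}-M^{14})\\
&\qquad+L^2(-1+2M^2+2M^4-M^8+M^{10})+L^3\,.
\end{align*}
The Alexander polynomial of $K_n$ is $n(s+s^{-1})-(2n-1)$. The irreducible polynomial $A_n$ divides $A$ and has degree $d$ in $L$, so the two agree up to a monomial.

\begin{proof}[Proof of Theorem~\ref{thmC}]
A root of $\Delta$ satisfies $s+s^{-1}=2-1/n$. For $n\neq0,1$ this number is either $3$ or not an algebraic integer, so $s$ is not a root of unity. The remaining admissibility condition, and the values of $k_\pm$, can be read from the following expansions.

\emph{First row.} By induction on $n\geq2$, the coefficient of $L^0$ in $A_n$ is $M^{8n-2}$, and that of $L^1$ is $M^{4n-4}(1-M^2+O(M^4))$. Therefore
\[
A_n(M,cM^{4n+2})=M^{8n-2}\big(1+c-cM^2+O(M^4)\big)\,.
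\]

\emph{Second row.} By induction on $m\geq1$, the two leading terms of $A_{-m}$ in $L$ are $M^{4m}L^{2m}$ and $(-1+M^2+O(M^4))L^{2m-1}$. Therefore
\[
A_{-m}(M,cM^{-4m})=(cM^{-4m})^{2m-1}\big(c-1+M^2+O(M^4)\big)\,.
\]

\emph{Third row.} The polynomials $u_m=M^{-4m}A_{-m}(M,cM^4)$ satisfy $u_0=1$, $u_1=1-c+cM^2+O(M^4)$ and
\[
u_m=\big(1-c+2cM^2+O(M^4)\big)u_{m-1}-M^4\big(1+O(M^2)\big)u_{m-2}\,.
\]
So $u_m=(1-c)^m+O(M^2)$, while $u_m=M^{2m}(1+O(M^2))$ for $c=1$.

By \cite{BW} and geometrization, an integral surgery with $|p|>4$ on a hyperbolic twist knot is hyperbolic. The manifolds in each of the first two rows are distinguished by their first homology. The last assertion follows from Theorems~\ref{thmA} and~\ref{thmB}.
\end{proof}

\begin{example}\label{ex-small}
We have $A_{-1}(M,M^4)=M^6(1+M^2)^2$. So $z_+=2$ and $\ell(Y)=5$ for $(4_1,4)$. With $s=M^2$ we also have
\begin{align*}
A_2(M,M^{10})&=s^7(2-s+s^3+4s^4+s^5-s^7+2s^8)\,,\\
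A_2(M,-M^{10})&=s^8(1-s^2)^3\,.
\end{align*}
So $z_+=8$ and $z_-=d=3$ for $(5_2,10)$.
\end{example}


\section{Donaldson--Thomas cohomology}

\subsection{Recollection on the perverse sheaf}\label{ssec-sheaf}

The classical truncation of $\Loc_G(Y)$ is $[R_G/G]$, where $R_G=\Hom(\pi_1(Y),G)$. Let $\omega$ be the determinant of the cotangent complex, restricted to the reduced stack. An orientation is a square root $\omega^{1/2}$.

\begin{definition}
An orientation is \emph{untwisted} if the stabilizer of every representation acts trivially on the corresponding fiber of $\omega^{1/2}$.
\end{definition}

Reidemeister torsion trivializes $\omega$. The resulting orientation has $\omega^{1/2}=\mathcal O$, so it is untwisted. We prove Theorem~\ref{thmA} for arbitrary untwisted orientations.

We need the local description of $\varphi$ from \cite{BBDJS,BBBBJ}. Suppose that the stack, with its d-critical structure, is the critical locus of a function $f$ on a smooth stack $\mathcal U$. Then $\varphi$ is the sheaf of vanishing cycles of $f$ on $\C_{\mathcal U}[\dim\mathcal U]$, tensored with the sign local system of the $\mu_2$-torsor of isomorphisms $\omega^{1/2}\simeq\omega_{\mathcal U}$ that are compatible with squares.

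Now let $G$ have semisimple rank at most one. By Lemma~\ref{lem-reducible}, all orbits in $R_G$ are closed. They are finite in number: this follows from Proposition~\ref{prop-count}, because representations of $\pi$ in $\PGL_2$ lift to $\SL_2$ and $\mathrm H_1(Y)$ is finite. By Luna's slice theorem, each connected component of $[R_G/G]$ has the form $[Z/H]$, where $H$ is the stabilizer of a representation $\rho$ and $Z$ is the spectrum of a local Artinian ring. The identity component $H^\circ$ acts trivially on $Z$. Indeed, either $\rho$ is irreducible and $H^\circ$ is central, or $Z$ is a reduced point.

Embed $Z$ equivariantly in its tangent space $U$. By averaging, the d-critical structure is represented near $0$ by an $H$-invariant function $f$ on $U$ with critical locus $Z$. So on this component $\varphi=\cL_\rho[-\dim H]$, where $\cL_\rho$ is a representation of $\pi_0H$. Its dimension is the Milnor number of $f$, which is the length of $Z$. The component contributes
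\begin{equation}\label{eq-contribution}
\big(\cL_\rho\otimes\mathrm H^\bullet(BH^\circ)\big)^{\pi_0H}[-\dim H]
\end{equation}
to $\cH^\bullet_G(Y)$. For an untwisted orientation,
\begin{equation}\label{eq-local}
\cL_\rho=\tilde{\mathrm H}^{\dim U-1}(F_f)\otimes\det U\otimes\det\mathrm{Lie}(H)\,,
\end{equation}
where $F_f$ is the Milnor fiber and the first factor is $\C$ if $U=0$. For $G$ of semisimple rank one we put
\[
b(G):=\sum_{\rho\text{ irreducible}}\dim\cL_\rho^{\pi_0H}\,.
\]

\subsection{Groups of rank one}

\begin{proposition}\label{prop-rank-one}
For $G=\SL_2$ or $\PGL_2$, with an untwisted orientation,
\[
\sum_i q^i\dim\cH^i_G(Y)=b(G)+\frac{2q^3}{1-q^4}+\Big(\frac{|p|}2-1\Big)\frac q{1-q^2}\,.
\]
Moreover $b(\SL_2)=z_+$ and $b(\PGL_2)=\frac12(z_++z_-+d)$.
\end{proposition}

\begin{proof}
In both cases the reducible representations are the characters of $\Z/p$, up to inversion. Of these, $\frac12|p|-1$ have as stabilizer the maximal torus $T$, and each contributes $q/(1-q^2)$. A representation with stabilizer $G$ contributes $q^3/(1-q^4)$. There are two of these for $\SL_2$ and one for $\PGL_2$. The remaining representation in $\PGL_2$ has order two, and its stabilizer is the normalizer of $T$. By \eqref{eq-local}, $\cL_\rho$ is then the sign character, so \eqref{eq-contribution} again gives $q^3/(1-q^4)$.

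Irreducible representations have finite stabilizers, so they contribute $b(G)$ in degree $0$. For $\SL_2$ they form a $\mu_2$-gerbe over $Z_+$. The center acts trivially on \eqref{eq-local}, whence $b(\SL_2)=z_+$.

For $\PGL_2$, the map $\Hom(\pi,\SL_2)\to\Hom(\pi,\PGL_2)$ is a torsor under $\mathrm H^1(E,\mu_2)=\mu_2$. So the irreducible part of the stack is
\[
\big[(Z_+\sqcup Z_-)/\mu_2\big]\,,
\]
where $\mu_2$ acts by $x\mapsto-x$. A free orbit contributes half of its length. The fixed points are the $d$ binary dihedral characters. By (R4), $x$ is a local coordinate on $X$ at such a point, so $Z=\Spec\C[x]/(x^j)$ for some $j$.

If $j=1$ then $\cL_\rho$ is trivial. If $j>1$, the involution acts by $-1$ on the line $U$ and permutes freely the $j+1$ points of $F_f$. Its trace is thus $-1$ on $\tilde{\mathrm H}^0(F_f)$ and $+1$ on $\cL_\rho$. In both cases the point contributes $(j+1)/2$. Summing these contributions gives $b(\PGL_2)$.
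\end{proof}

Together with Proposition~\ref{prop-count}, this gives
\begin{equation}\label{eq-defect}
b(\SL_2)-b(\PGL_2)=\tfrac12(z_+-z_--d)=\tfrac12(k_--k_+)\,,
\end{equation}
which proves Theorem~\ref{thmA}(1).

\begin{remark}\label{rem-orientations}
Changing the orientation twists each $\cL_\rho$ by a sign character. For $\PGL_2$ this can only replace some contributions $(j+1)/2$ by $(j-1)/2$. For $\SL_2$ nothing changes as long as the center acts trivially on $\omega^{1/2}$. Reducible representations contribute in odd degrees whatever the orientation. So if $k_->k_+$, then $\dim\cH^0_{\SL_2}(Y)>\dim\cH^0_{\PGL_2}(Y)$ for all such choices.
\end{remark}

\begin{lemma}\label{lem-floer}
We have $\dim HP^0_\#(Y)\leq\ell(Y)$.
\end{lemma}

\begin{proof}
The group $HP^\bullet_\#(Y)$ is the cohomology of the sheaf of vanishing cycles on $R_{\SL_2}$. The orientation plays no role in what follows. On an orbit $\SL_2/H$ of complex dimension $e$, this sheaf is a local system shifted by $e$, whose rank is the length of the slice $Z$. The orbit retracts onto a closed connected manifold of real dimension $e$. Its contribution to $HP^0_\#$ is therefore a top cohomology group, of dimension at most that rank. The lengths of the slices add up to $\ell(Y)$.
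\end{proof}

\subsection{Groups of higher rank}

Let $G$ be semisimple of rank $r$, with maximal torus $T$ and $\mathfrak t=\mathrm{Lie}(T)$. For a root $\alpha$, let $G_\alpha\supset T$ be the Levi subgroup with roots $\pm\alpha$.

We use the following theorem of Kinjo, Park and Safronov \cite[Theorem B]{KPS}; see also \cite{Des}. Let $P\subset G$ be a parabolic subgroup with Levi factor $G'$ and nilradical $\mathfrak u$, and consider
\[
\Loc_{G'}(Y)\xleftarrow{\ \mathrm{gr}\ }\Loc_P(Y)\xrightarrow{\ \mathrm{ev}\ }\Loc_G(Y)\,.
\]
Then there is an isomorphism
\begin{equation}\label{eq-KPS}
\varphi_{G'}\simeq\mathrm{gr}_*\,\mathrm{ev}^!\,\varphi_G\,.
\end{equation}
There is no shift here because $\chi(Y)=0$. The orientation of $\Loc_{G'}(Y)$ is the restriction of $\omega^{1/2}$, corrected by $\det R\Gamma(Y,\mathfrak u)^{\pm1}$. Computing with cellular cochains, an automorphism $g$ of a local system acts on this determinant by $\det(g|\mathfrak u)^{\chi(Y)}=1$. So the induced orientation is again untwisted.

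\begin{proposition}\label{prop-higher}
The number $\sum_{\alpha>0}b(G_\alpha)$ is determined by the graded vector space $\cH^\bullet_G(Y)$ and the Poincar\'e polynomial of the flag variety of $G$.
\end{proposition}

\begin{proof}
For a Levi subgroup $G'\supset T$, consider the finitely generated graded $\C[\mathfrak t]$-module
\[
\mathrm H^\bullet_T(R_{G'},\varphi_{G'})=\cH^\bullet_{G'}(Y)\otimes_{\mathrm H^\bullet(BG')}\C[\mathfrak t]\,.
\]
Let $\mathcal M_{G'}$ be its part in degrees congruent to $r-1$ modulo $2$. The Hilbert series of $\mathcal M_G$ is determined by the data in the statement.

Let $\xi\in\mathfrak t$ have centralizer $G'$, and choose a parabolic subgroup $P$ with Levi factor $G'$. The map $\mathrm{ev}$ is the closed immersion $i\colon[R_P/P]\to[R_G/P]$ followed by a smooth map. So \eqref{eq-KPS} identifies $\mathrm H^\bullet_T(R_{G'},\varphi_{G'})$ with $\mathrm H^\bullet_T(R_P,i^!\varphi_G)$, up to an even shift. The vector field $\xi$ vanishes on $R_G$ exactly along $R_{G'}\subset R_P$. By the localization theorem \cite{GKM}, the equivariant cohomology of $R_G\setminus R_P$ vanishes after localizing at $\xi$. Hence $\mathcal M_G$ and $\mathcal M_{G'}$ have isomorphic localizations at $\xi$.

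By \eqref{eq-contribution} we have $\mathcal M_T=0$. For $G_\alpha$, the stabilizer of a reducible representation has dimension $r$ or $r+2$, so it contributes nothing to $\mathcal M_{G_\alpha}$. The stabilizer of an irreducible representation has as identity component the connected center, whose Lie algebra is $\ker\alpha$. Hence, forgetting the grading, $\mathcal M_{G_\alpha}$ is a sum of $b(G_\alpha)$ copies of
\[
\C[\ker\alpha]\otimes_{\C[\mathfrak t]^{s_\alpha}}\C[\mathfrak t]=\C[\mathfrak t]/(\alpha^2)\,.
\]
So $\mathcal M_G$ is supported on the root hyperplanes, with multiplicity $2b(G_\alpha)$ along $\ker\alpha$. Its Hilbert series, multiplied by $(1-q^2)^{r-1}$, therefore tends to $2\sum_{\alpha>0}b(G_\alpha)$ as $q\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}(2)]
The flag varieties of $\Sp_{2r}$ and $\SO_{2r+1}$ have the same Poincar\'e polynomial. In both groups, $r(r-1)$ positive roots have $G_\alpha\simeq\GL_2\times\mathbb G_m^{r-2}$. For this group, irreducible representations have connected stabilizers. So $b(G_\alpha)$ is the sum of the lengths of their slices, and is the same on both sides.

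The other $r$ positive roots have $G_\alpha\simeq G_1\times\mathbb G_m^{r-1}$, with $G_1=\SL_2$ for $\Sp_{2r}$ and $G_1=\PGL_2$ for $\SO_{2r+1}$. Since $\pi_1(Y)$ has $|p|$ characters, the computation of Proposition~\ref{prop-rank-one} gives $b(G_\alpha)=|p|^{r-1}b(G_1)$. By \eqref{eq-defect}, the two sums in Proposition~\ref{prop-higher} differ by
\[
\tfrac12\,r\,|p|^{r-1}(k_--k_+)\neq0\,.\qedhere
\]
\end{proof}


\section{Skein modules}

\subsection{Recollection on the quantum torus}

Put $\bO=\C[[\hbar]]$, $\bF=\C((\hbar))$ and $t=-e^\hbar$. Skein modules over these rings are obtained by ordinary extension of scalars, without completion. Thus $\dim_{\C(t)}\Sk(Y)=\dim_\bF\Sk(Y;\bF)$.

Let $\cT_\bO$ be the $\bO$-algebra with basis $e_u$, for $u\in\mathrm H_1(\partial E)$, and product $e_ue_v=t^{u\wedge v}e_{u+v}$. Let $\sigma$ be the involution $e_u\mapsto e_{-u}$. By \cite{FG}, the skein algebra of $\partial E$ is $\cT_\bO^\sigma$, a simple curve of class $u$ being $[u]=e_u+e_{-u}$. We set
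\[
\hM=-e_\mu\,,\qquad\hG=-e_\gamma\,,\qquad\delta=\hM-\hM^{-1}\,.
\]
Then $\hG\hM=t^{\pm2}\hM\hG$, and
\begin{equation}\label{eq-delta}
\delta\,\hG=(\hM\hG+\hM^{-1}\hG^{-1})-\hM^{-1}(\hG+\hG^{-1})\,.
\end{equation}
The two expressions in parentheses are $t^{\pm1}[\mu+\gamma]$ and $-[\gamma]$.

By L\^e's theorem \cite[Theorem 2]{Le}, the module $N_\bO=\Sk(E;\bO)$ is free of rank $d+1$ over $\bO[\hM+\hM^{-1}]$. Modulo $\hbar$ it is the ring in (R1), a knot corresponding to minus its trace \cite{PS}.

Write $\cT=\cT_\bO[\hbar^{-1}]$, $\cA=\cT^\sigma$ and $N=N_\bO[\hbar^{-1}]$. Our main object is
\[
\cN:=\cT\otimes_\cA N\,.
\]
It carries an involution $\sigma$ whose invariants are $N$. A superscript $-$ will denote the $(-1)$-eigenspace of $\sigma$.

\begin{proposition}\label{prop-cokernel}
We have $\Sk(Y;\bF)\simeq\big(\cN/(\hG-1)\cN\big)^-$.
\end{proposition}

\begin{proof}
Let $V$ be the filling solid torus. Its meridian is $\gamma$ and its core is parallel to $\mu$. The module $\Sk(V;\bF)$ has a basis consisting of the Chebyshev polynomials $S_{n-1}([\mu])$, for $n\geq1$, and $[\gamma]$ acts on the $n$-th one by $-(t^{2n}+t^{-2n})$. The elements $[\mu]$ and $[\gamma]$ generate $\cA$. It follows that
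\[
S_{n-1}([\mu])\longmapsto(-1)^{n-1}(\hM^n-\hM^{-n})
\]
is an isomorphism of right $\cA$-modules from $\Sk(V;\bF)$ to $\big(\cT/(\hG-1)\cT\big)^-$. Now apply Proposition~\ref{prop-gluing}.
\end{proof}

\subsection{A lattice and its classical limit}

Let $F=\bO[\hM^{\pm1}]\,N_\bO\subset\cN$. Every power of $\hG$ is a combination of $1$ and $\hG$ with coefficients in $\Z[\hG+\hG^{-1}]$. Hence
\[
\cT_\bO N_\bO=F+\bO[\hM^{\pm1}]\,\hG N_\bO\,,
\]
and $\cN$ is finitely generated over $\bF[\hM^{\pm1}]$. It is also torsion free. Indeed its torsion is a finite dimensional $\cT$-module, and this must vanish because $t$ is not a root of unity.

By Galois descent from $\bF(\hM)$ to $\bF(\hM+\hM^{-1})$, a basis of $N_\bO$ over $\bO[\hM+\hM^{-1}]$ is a basis of $F$ over $\bO[\hM^{\pm1}]$. By \eqref{eq-delta} we have $\cT_\bO N_\bO\subset\delta^{-1}F$. We define
\[
\Lambda:=\{v\in\cN\mid\delta v\in F\}\,,\qquad\Lambda_0:=\Lambda/\hbar\Lambda\,,\qquad Q_0:=\Lambda_0/(\hG-1)\Lambda_0\,.
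\]

\begin{lemma}\label{lem-lattice}
The $\bO[\hM^{\pm1}]$-module $\Lambda$ is free of rank $d+1$, is stable under $\hG^{\pm1}$ and $\sigma$, and satisfies $\Lambda[\hbar^{-1}]=\cN$. The operator $\hG-1$ is injective on $\Lambda_0$, and
\[
\mathrm{rank}_{\C[\hG^{\pm1}]}\Lambda_0=|p|+D\,,\qquad\dim Q_0=|p|+D-2k_+\,.
\]
\end{lemma}

\begin{proof}
The equality $\Lambda[\hbar^{-1}]=\cN$ follows from $\cT_\bO N_\bO\subset\Lambda$. An element $v\in\cN$ lies in $\Lambda$ if and only if $fv\in\cT_\bO N_\bO$ for some $f\in\bO[\hM^{\pm1}]$ not divisible by $\hbar$. This condition is stable under $\hG^{\pm1}$ and $\sigma$.

The quotient $\Lambda/F$ is a submodule of $\delta^{-1}F/F\simeq F/(\hM-1)F\oplus F/(\hM+1)F$. It splits accordingly, and each part is saturated over $\bO$, hence a direct summand. So $\Lambda$ is obtained from $F$ by dividing some vectors of a basis by $\hM-1$, and then some vectors of another basis by $\hM+1$. It is therefore free.

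After inverting $\delta$, the module $\Lambda_0$ becomes the ring in (R1), extended by $x=M+M^{-1}$ with $M=\hM$. By \eqref{eq-delta}, $\hG$ acts on it as multiplication by
\[
\frac{\tr(\mu\gamma)-M^{-1}\tr\gamma}{M-M^{-1}}\,.
\]
This function is $M^{-p}$ on the abelian component and $\Gamma$ on $\tilde X$. So the characteristic polynomial of $\hG$ on $\Lambda_0$ is $(c-M^{-p})\,M^{-pd}A(M,cM^p)$. Take its span, first for $c$ an indeterminate and then for $c=1$, and use \eqref{eq-span}.
\end{proof}

\begin{lemma}\label{lem-classical}
We have $\dim Q_0^-=\ell(Y)$.
\end{lemma}

\begin{proof}
Decompose $Q_0$ into generalized eigenspaces for $\hM$. The involution $\sigma$ exchanges those for $\zeta$ and $\zeta^{-1}$. We claim that those for $\pm1$ are lines on which $\sigma=-1$. Given the claim, Lemma~\ref{lem-lattice} and Proposition~\ref{prop-count} yield
\[
\dim Q_0^-=\tfrac12(\dim Q_0-2)+2=\tfrac12|p|+z_++1=\ell(Y)\,.
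\]

Multiplying each link by $-1$ raised to its linking number with $K$ gives an automorphism of $\Lambda$. It commutes with $\sigma$, it commutes with $\hG$ since $p$ is even, and it changes the sign of $\hM$. So it suffices to treat $\zeta=1$.

Let $\mathcal R$ be the local ring of $\C[M^{\pm1}]$ at $1$. Since $\Delta(1)\neq0$, the abelian component is disjoint from $\tilde X$ over $\mathcal R$. At $M=1$ the eigenvalue of $\hG$ is $1$ on the former, and $-1$ on the latter by (R5). Thus $\Lambda_0\otimes\mathcal R$ splits in two parts, and $\hG-1$ is invertible on the nonabelian one. The abelian part is a lattice $\Lambda^{ab}$ with $\mathcal R\subset\Lambda^{ab}\subset\delta^{-1}\mathcal R$. So the generalized eigenspace of $Q_0$ for $\zeta=1$ is the line $\Lambda^{ab}/(M^{-p}-1)\Lambda^{ab}$. It remains to find an element of $\Lambda^-$ that generates $\Lambda^{ab}$.

With $\emptyset$ the empty link, consider
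\[
\beta=(\hM\hG+\hM^{-1}\hG^{-1}-\hG-\hG^{-1})\,\emptyset=t^{\pm1}[\mu+\gamma]+[\gamma]\ \in N_\bO\,.
\]
By \eqref{eq-delta}, $\beta\in(\hM-1)\cN$. Modulo $\hbar$, it is $\tr(\mu\gamma)-\tr\gamma$. This function vanishes on the scheme $\{x=2\}$, both on the abelian component and, by \eqref{eq-gamma}, on $X$. Therefore
\[
\beta=(\hM+\hM^{-1}-2)\,n'+\hbar\,n\qquad\text{with }n,n'\in N_\bO\,,
\]
and $n\in(\hM-1)\cN$.

Apply the Kauffman bracket $\langle-\rangle$ of $S^3\supset E$. Modulo $\hbar$ it is evaluation at the trivial character. The curves $\gamma$ and $\mu+\gamma$ are both isotopic to $K$, with framings that differ by one. Hence $\langle\beta\rangle=(1-t^j)\langle[\gamma]\rangle$ with $j\in\{\pm2,\pm4\}$, and this has order exactly one in $\hbar$. On the other hand
\[
\langle(\hM+\hM^{-1}-2)n'\rangle=(t^2+t^{-2}-2)\langle n'\rangle\in\hbar^2\bO\,.
\]
So $\langle n\rangle$ is a unit, which means that $n$ does not vanish at the trivial character. The element $\frac{\hM+1}{\hM-1}\,n$ lies in $\Lambda^-$, and its abelian component generates $\delta^{-1}\mathcal R$. It therefore generates $\Lambda^{ab}$.
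\end{proof}

\subsection{Comparing the generic cokernel with the classical one}

The next lemma shows that, at generic parameter, no intersection is lost at infinity.

\begin{lemma}\label{lem-index}
The space $\cN/(\hG-1)\cN$ is finite dimensional, of dimension at least $|p|+D$.
\end{lemma}

\begin{proof}
Each $v\in\cN$ satisfies a nontrivial relation $\sum_if_i(\hM)\hG^iv=0$, because $\cN$ has finite rank over $\bF[\hM^{\pm1}]$. Multiplying this relation by powers of $\hM$ shows that the elements $\hM^jv$ span a finite dimensional space over $\bF(\hG)$. So $\cN$ has finite rank $s$ over $\bF[\hG^{\pm1}]$.

Take elements of $\Lambda$ whose images in $\Lambda_0$ are independent over $\C[\hG^{\pm1}]$. They are independent over $\bF[\hG^{\pm1}]$, as one sees by rescaling a relation and reducing it modulo $\hbar$. Hence $s\geq|p|+D$.

Choose a finitely generated $\bF[\hG^{\pm1}]$-submodule $\cN_0$ of rank $s$ that generates $\cN$ over $\bF[\hM^{\pm1}]$, and put $\cN_j=\sum_{|i|\leq j}\hM^i\cN_0$. There is a nonzero polynomial $g$ with $g(\hG)\hM^{\pm1}\cN_0\subset\cN_0$. Then $\cN_{j+1}/\cN_j$ is annihilated by $g(t^{2j}\hG)\,g(t^{-2j}\hG)$. Since $t$ is not a root of unity, this polynomial does not vanish at $\hG=1$ for large $j$.

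So for large $j$ the operator $\hG-1$ is bijective on $\cN/\cN_j$, and its cokernels on $\cN$ and on $\cN_j$ agree. The module $\cN_j$ is finitely generated of rank $s$, so this cokernel has finite dimension at least $s$.
\end{proof}

Let $\cF$ be the space of $\bF$-linear forms on $\cN$ that vanish on $(\hG-1)\cN$. We call a linear form \emph{bounded} on a subset if it maps that subset into $\hbar^{-j}\bO$ for some $j$. Let $\cF_b\subset\cF$ consist of the forms that are bounded on $\Lambda$.

\begin{lemma}\label{lem-bounded}
The following hold.
\begin{enumerate}
\item We have $\dim\cF_b=\dim Q_0$ and $\dim\cF_b^-=\dim Q_0^-$.
\item The quotient $\cF/\cF_b$ is the direct sum of two subspaces exchanged by $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $\Lambda^*=\Hom_\bO(\Lambda,\bO)$ is torsion free and $\hbar$-adically complete, and its reduction is the full dual of $\Lambda_0$. The operator $\hG-1$ is injective on $\Lambda_0$. So its transpose is surjective on $\Lambda^*$ modulo $\hbar$, and hence surjective on $\Lambda^*$. Its kernel is complete and torsion free, with reduction $Q_0^*$, compatibly with $\sigma$. Inverting $\hbar$ proves (1).

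For (2), choose a basis $v_0,\dots,v_d$ of $\Lambda$ over $\bO[\hM^{\pm1}]$. Call a form \emph{right bounded} if it is bounded on the vectors $\hM^jv_i$ with $j\geq0$, and \emph{left bounded} if it is bounded on those with $j<0$. The matrix of $\sigma$ in this basis consists of Laurent polynomials over $\bO$, so $\sigma$ exchanges the two notions. A form has both properties exactly when it is bounded on $\Lambda$. It therefore suffices to write each $\phi\in\cF$ as the sum of a left bounded and a right bounded element of $\cF$.

Let $\phi_+$ agree with $\phi$ on $\hM^jv_i$ for $j\geq0$, and vanish on $\hM^jv_i$ for $j<0$. The operator $\hG$ changes the exponent $j$ by a bounded amount. Hence $\phi_+\circ(\hG-1)$ vanishes on all but finitely many $\hM^jv_i$, and so is bounded on $\Lambda$. By the surjectivity proved above, there is a form $\psi$, bounded on $\Lambda$, such that $\psi\circ(\hG-1)=\phi_+\circ(\hG-1)$. Then
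\[
\phi=(\phi_+-\psi)+(\phi-\phi_++\psi)
\]
is the required decomposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The first inequality is Lemma~\ref{lem-floer}. By Proposition~\ref{prop-cokernel} and Lemma~\ref{lem-bounded},
\[
\dim_{\C(t)}\Sk(Y)=\dim\cF^-=\dim Q_0^-+\tfrac12(\dim\cF-\dim Q_0)\,.
\]
The first term is $\ell(Y)$, by Lemma~\ref{lem-classical}. The second is at least $k_+$, by Lemmas~\ref{lem-lattice} and~\ref{lem-index}.
\end{proof}


\appendix

\section{Gluing skein modules along a torus}\label{appendix}

Let $\Sigma$ be a torus, and fix two points $P_1,P_2\in\Sigma$. Let $\mathcal S$ be the Kauffman bracket skein algebra, over $\bF$, of tangles in $\Sigma\times[0,1]$ with endpoints $P_1,P_2$ at each end. Let $\mathcal I\subset\mathcal S$ be the ideal spanned by the tangles that are disjoint from $\Sigma\times\{\frac12\}$.

\begin{lemma}\label{lem-two-strands}
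We have $\mathcal I=\mathcal S$.
\end{lemma}

\begin{proof}
Write $\Sigma=\mathbb R^2/\Z^2$, and assume that both coordinates of $P_1$ and $P_2$ differ. Frame braids by the constant vector in the second direction. This maps the two-strand braid group of $\Sigma$ to the units of $\mathcal S$. In $\mathcal S/\mathcal I$, the Kauffman relation turns a half twist into the scalar $t^{\pm1}$.

Let $\xi_i$ move $P_i$ once around the first direction, and let $\eta$ move $P_1$ once around the second. The quotient of the braid group by the normal closure of a half twist is $\mathrm H_1(\Sigma)$, in which $\xi_1$ and $\xi_2$ agree. The commutator of $\xi_1$ and $\eta$ moves $P_1$ once around $P_2$. So in $\mathcal S/\mathcal I$ we have
\[
\xi_2=t^j\xi_1\quad\text{for some }j\in\Z\,,\qquad\xi_1\eta=t^{\pm2}\eta\,\xi_1\,.
\]

The circles through $P_1$ and $P_2$ in the first direction cut $\Sigma$ into two annuli. Let $C_1$ and $C_2$ be the elements of $\mathcal S$ obtained by adding the core of either annulus to the identity tangle. Each core can be pushed next to either strand, and the resulting crossing can be resolved. With suitable labels this gives
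\begin{align*}
C_1&=t\,\xi_1+t^{-1}\xi_1^{-1}=t^{-1}\xi_2+t\,\xi_2^{-1}\,,\\
C_2&=t^{-1}\xi_1+t\,\xi_1^{-1}=t\,\xi_2+t^{-1}\xi_2^{-1}\,.
\end{align*}
In $\mathcal S/\mathcal I$, both $(t-t^{j-1})\xi_1$ and $(t^{-1}-t^{j+1})\xi_1$ are therefore scalar multiples of $\xi_1^{-1}$. At least one of the two coefficients is nonzero, so $\xi_1^2$ is a scalar. But $\xi_1^2\eta=t^{\pm4}\eta\,\xi_1^2$, and $t^4\neq1$. Hence $\mathcal S/\mathcal I=0$.
\end{proof}

\begin{proposition}\label{prop-gluing}
If $Y=E\cup V$ is a Dehn filling, the natural map
\[
\Sk(V;\bF)\otimes_\cA\Sk(E;\bF)\longrightarrow\Sk(Y;\bF)
\]
is an isomorphism.
\end{proposition}

\begin{proof}
The empty link generates $\Sk(V;\bF)$ over $\cA$, so the map $n\mapsto\emptyset\otimes n$ from $\Sk(E;\bF)$ to the tensor product is surjective. The map $\Sk(E;\bF)\to\Sk(Y;\bF)$ is surjective too, and its kernel is spanned by handle slides \cite{Prz}. A handle slide has the form $(\alpha-\alpha')\circ u$. Here $u$ is a tangle in $E$ with two endpoints, and $\alpha,\alpha'$ are arcs in a collar of $\partial E$ that become isotopic after $V$ is attached. It suffices to show that these elements vanish in the tensor product.

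By Lemma~\ref{lem-two-strands}, the identity on two strands is a sum $\sum_if_i\circ g_i$, where $g_i$ is a skein from two points to none and $f_i$ is a skein from none to two. Then $\alpha f_i$ and $\alpha'f_i$ lie in $\cA$, and they have the same effect on $\emptyset\in\Sk(V;\bF)$. Therefore
\[
\emptyset\otimes(\alpha-\alpha')\,u=\sum_i\emptyset\cdot(\alpha f_i-\alpha'f_i)\otimes g_iu=0\,.\qedhere
\]
\end{proof}


\end{document}
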